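\documentclass[twoside]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\newcommand{\lra}{\longrightarrow}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coker}{coker}
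\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\newenvironment{pf}[1][Proof]{\par\smallskip\noindent{\bf #1:} }{\hfill$\Diamond$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Hodge Index Theorem for Hochster's Theta Pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a hypersurface ring of dimension $2m-1$ Hochster's Theta
pairing is semi-definite of sign $(-1)^m$. The ambient regular local ring is
arbitrary: it may have positive characteristic, or be ramified of mixed
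characteristic. This proves a conjecture of Moore, Piepmeyer, Spiroff and
Walker. The conjectures of Dao and Kurano on the vanishing of the pairing and
on its behaviour under duality follow.
\end{abstract}

\maketitle

\section*{Introduction}

A topological formula for an algebraic invariant tells us when the invariant
vanishes, but its sign is usually decided by Hodge theory.
{\em Hochster's Theta pairing} of two modules on a hypersurface ring is a good
example. Buchweitz and van Straten \cite{BvS} identified it, for an isolated
complex singularity, with a linking number, and deduced that it is zero in even
dimension. Moore, Piepmeyer, Spiroff and Walker \cite{MPSW} conjectured that it
is {\em semi-definite} in odd dimension. Brown and Walker \cite{BW} proved this
over fields of characteristic zero, using the polarised mixed Hodge structure
on the cohomology of the Milnor fibre.

Here we prove the conjecture for all hypersurface rings. In place of the linking
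number we use an intersection number on the double locus of an alteration.
To find its sign we need Hodge--Riemann inequalities over the residue field.
This cannot be avoided, because already for a cone the conjecture is the
non-strict form of Grothendieck's standard conjecture of Hodge type for a
projective hypersurface. We derive the inequalities from purity. A class of the
wrong sign is amplified in high tensor powers of a local system, until it
produces a degenerate intersection form on a contractible curve. The use of
tensor powers and large monodromy is modelled on Deligne's proof of the Weil
conjectures \cite{WeilI}.

Section 1 collects notation and tools. In section 2 we review what was known and
state the main theorem. Section 3 expresses the pairing by Chern classes on a
blow-up. Section 4 contains the amplification argument, and section 5 turns it
into Hodge--Riemann relations with real coefficients. In section 6 we attach a
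harmonic class to a module and prove the main theorem. The last section draws
the consequences.

\section{Preliminaries}

{\bf The Theta pairing.}
Throughout, $(P,\fm)$ is a regular local ring of dimension $n+1$ and
$0\ne f\in\fm$. We put $R=P/(f)$ and $U=\Spec R\setminus\{\fm\}$. Modules are
finitely generated. A maximal Cohen--Macaulay module is the cokernel of a square
matrix $A$ over $P$ belonging to a matrix factorisation $AB=BA=f$, and so all
resolutions over $R$ become $2$-periodic \cite{Ei}. Call $M$ {\em perfect on
$U$} if it has finite projective dimension at each point of $U$. For such $M$
and any $N$, Hochster \cite{Ho} defines
\[
\theta(M,N)=\length\Tor^R_{2i}(M,N)-\length\Tor^R_{2i+1}(M,N),\qquad i\gg0 .
\]
The pairing is symmetric and additive, and it vanishes if one module is free or
has finite length. For an isolated singularity every module is perfect on $U$.
In general these are exactly the modules for which $\theta(M,M)$ makes sense
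\cite[Theorem 1.9]{HW}.

\medskip
{\bf Lefschetz modules.}
Let $H=\bigoplus_{i=0}^qH^i$ be a finite dimensional vector space in
characteristic zero, with a symmetric perfect pairing $\int xy$ between $H^i$
and $H^{q-i}$. Let $L$ be a self-adjoint operator of degree one such that the
maps $L^{q-2i}:H^i\to H^{q-i}$ are bijective. Then $SL_2$ acts on $H$, with
raising operator $L$ and a lowering operator $\Lambda$, and $H^i$ has
{\em weight} $2i-q$. With $*=e^Le^{-\Lambda}e^L$ we put
\[
\langle x,y\rangle=(-1)^i\int x\cdot{*y}\qquad(x\in H^i).
\]
This symmetric form is multiplicative in tensor products and makes $\Lambda$
adjoint to $L$. For primitive $x,y\in H^i$ and $j\le q-2i$, the number
$\langle L^jx,L^jy\rangle$ is $(-1)^i\int xyL^{q-2i}$ times a positive rational
constant. If $H$ is real and the form is positive definite, we say that $H$ is
{\em polarised by $L$, of degree $q$}.

\begin{lemma}[Descent Lemma, {\cite[1.16]{CKS}, \cite[Theorem 3.2]{Ca}}]\label{descent}
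Let $\xi$ be self-adjoint of degree one and commute with $L$. If $H$ is
polarised by $L+t\xi$ for all $t\ge0$, then $H/\ker\xi$, with the pairing
$\int xy\xi$, is polarised by $L$, of degree $q-1$.
\end{lemma}

The next lemma is an algebraic form of the Schwarz lemma of Griffiths and Schmid.

\begin{lemma}\label{schwarz}
Let $\xi$ be self-adjoint of degree one and commute with $L$. If $H$ is
polarised by $L_t=L+t\xi$ for $-1\le t\le1$, then the operator norm of $\xi$,
taken with respect to $L$, is bounded in terms of $q$ and $\dim H$ alone.
\end{lemma}

\begin{pf}
Consider the polynomial
$p(t)=\prod_{2i<q}\det(L_t^{q-2i}:H^i\to H^{q-i})^{q-2i}$,
normalised to have maximum $1$ on $[-1,1]$. It has no zero there. The operator
$g=\frac12[\xi,\Lambda_t]$ has degree zero and $[g,L_t]=\xi$. So, to first
order in $t$, the whole $SL_2$-action changes by conjugation with $g$. If
$\mathsf h$ is the weight operator, this gives
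\[
(\log p)'=\tr(\mathsf hg)=\tr(\xi\Lambda_t),\qquad
\Lambda_t'=\tfrac12[[\xi,\Lambda_t],\Lambda_t]=*^{-1}\xi*=-\xi^\dagger ,
\]
where $\dagger$ is the adjoint for $L_t$. We used that $\xi$, like $L_t$, is a
highest vector of weight $2$ in $\End H$. Hence
$(\log p)''=-\tr(\xi\xi^\dagger)\le0$. The non-negative log-concave polynomials
on $[-1,1]$ of bounded degree and with maximum $1$ form a compact set. None of
them vanishes at $0$, since $p(t)p(-t)\le p(0)^2$. So $(\log p)''(0)$ is bounded.
\end{pf}

{\bf Monodromy and purity.}
Over an algebraically closed field we write $H^*(X)$ for $\ell$-adic cohomology
and suppress Tate twists. Algebraic classes have rational coefficients. By the
hard Lefschetz theorem \cite{WeilII}, an ample class on a smooth projective $X$
defines a form $\langle\,,\rangle$ on $\bigoplus H^{2i}(X)$. The
{\em vanishing cohomology} of a smooth ample divisor $Y\subset X$ is the
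orthogonal complement of $H^*(X)$ in the middle cohomology of $Y$.

\begin{theorem}[{\cite[4.4.1]{WeilII}}]\label{deligne}
If the generic pencil of hyperplane sections of $X$ is a Lefschetz pencil with
fibres of even dimension, then its monodromy group on the vanishing cohomology
is finite or Zariski dense in the orthogonal group.
\end{theorem}

Note also that the geometric monodromy group of the generic line through a given
point of a linear system is normal in the monodromy group of the whole system.
Indeed, this line is the generic fibre of the projection from the point.

\begin{lemma}\label{purity}
Let $\Sigma$ be a connected curve with negative definite intersection matrix on
a smooth projective surface $S$. Let $\cW$ be a direct summand of the cohomology
of a smooth projective family over a dense open part of $S$, and let $\cF$ be its
intersection complex, starting in degree $0$. Then
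$H^2_\Sigma(S,\cF)\to H^2(\Sigma,\cF)$ is bijective.
\end{lemma}

\begin{pf}
By generic base change we may specialise to $\overline\F_p$. There $\Sigma$ can
be contracted to a point of a projective surface \cite[2.9]{Ar1}. By the
decomposition theorem \cite[5.3.8, 5.4.5]{BBD}, the direct image of $\cF$ is the
sum of an intersection complex and a complex supported at that point. The first
summand contributes to neither group, and on the second the map is the identity.
\end{pf}

\section{The sign of $\theta(M,M)$}

For $n=0$ the pairing is zero. For curves the sign can be seen directly.

\begin{example}\label{curves}
Let $n=1$ and $f=\prod f_i$, with $f_i$ powers of distinct primes. A module $M$
that is perfect on $U$ is free at the generic point of $f_i=0$, say of rank
$a_i$. For $i\ne j$ one has $\theta(P/f_i,P/f_j)=\length P/(f_i,f_j)$. Together
with $\theta(R,-)=0$ this gives
\[
\theta(M,M)=-\sum_{i<j}(a_i-a_j)^2\,\length P/(f_i,f_j)\le0 .
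\]
\end{example}

In higher dimension there is the index theorem of Buchweitz and van Straten.

\begin{theorem}[\cite{BvS}]
Let $f\in\C\{x_0,\dots,x_n\}$ have an isolated singularity. For even $n$ the
Theta pairing vanishes. For odd $n$, $\theta(M,N)$ is the linking number of the
classes $\ch(M)$ and $\ch(N)$ on the link.
\end{theorem}

The linking form is indefinite in general. But on the cone over a smooth
projective hypersurface, $\theta$ is a negative multiple of the intersection
form on primitive {\em algebraic} classes \cite{BvS,MPSW}. This suggested the
following.

\begin{conjecture}[{\cite[3.6]{MPSW}, \cite[3.1(5)]{DK}}]\label{conj}
If $R$ is an isolated singularity of dimension $2m-1$, then $(-1)^m\theta$ is
positive semi-definite.
\end{conjecture}

Over a field of characteristic zero this was proved for cones in \cite{MPSW} and
in general in \cite{BW}. Outside characteristic zero it was known for $n\le3$
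\cite{DK} and for certain graded modules that lift to characteristic zero
\cite{CW}. The vanishing in even dimension was conjectured by Dao \cite{Dao}. It
was shown for cones in \cite{MPSW}, in characteristic zero in \cite{BvS,PV}, and
in positive characteristic, under mild assumptions, in \cite{Wa}. We can now
state our result.

\begin{main}
Let $P$ be any regular local ring, let $R=P/(f)$ have dimension $n$, and let $M$
and $N$ be $R$-modules that are perfect on $U$.
\begin{enumerate}[\rm(i)]
\item If $n=2m-1$, then
\[
(-1)^m\,\theta(M,M)\ge0\qquad\text{and}\qquad
\theta(M,N)^2\le\theta(M,M)\,\theta(N,N).
\]
\item If $n$ is even, then $\theta(M,N)=0$.
\end{enumerate}
\end{main}

Our concern is (i); part (ii) comes out of the same estimate. Direct sums and
syzygies realise all integral combinations of modules, so it is enough to study
$\theta(M,M)$. We may assume that $M$ is maximal Cohen--Macaulay and, by Example
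\ref{curves}, that $n\ge2$. Then $U$ is connected and $M$ is locally free of
constant rank on $U$.

\section{Interpretation in intersection theory}

We use Chow groups with rational coefficients and the Riemann--Roch map
$\tau=\sum\tau_i$ for schemes of finite type over $P$ \cite[Chapter 18 and
20.1]{Fu}.

\medskip
{\bf Elementary divisors.}
Let $M=\coker A$ be as above, with $A$ of size $r$. At each point of $U$ the
matrix $A$ is equivalent to $\operatorname{diag}(1,\dots,1,f,\dots,f)$. Each of
its ideals of minors is therefore a power of $f$ times an ideal of finite
colength. So there is a blow-up $\cX\to\Spec P$ of an $\fm$-primary ideal on
which $\fm$ and all these ideals become invertible. A subset of $\cX$ will be
called {\em compact} if it lies in the closed fibre.

Locally on $\cX$, the matrix $A$ is equivalent to
$\operatorname{diag}(a_1,\dots,a_r)$ with
$1=a_0\mid a_1\mid\dots\mid a_r\mid a_{r+1}=f$. The quotients $a_l/a_{l-1}$
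define effective Cartier divisors $\Delta_l$ with $\sum\Delta_l=\dv f$. If $\cC$
is the cokernel of $A$ on $\cX$, then $\cC_l=a_{l-1}\cC/a_l\cC$ is a vector bundle
on $\Delta_l$. Exactly one of the $\Delta_l$ is not compact, and we give it the
new index $0$. Put
\[
c_l=\ch(\cC_l)\,\frac{1-e^{-\Delta_l}}{\Delta_l},
\]
an operational class on $\Delta_l$. The perfect complex $\cC$ is zero in
$K^0(\cX)$. So by \cite[18.1.2]{Fu}, for each cycle $\sigma$ on a scheme over
$\cX$, we have in the Chow group of that scheme
\begin{equation}\label{trivial}
\sum_lc_l\cap(\Delta_l\cdot\sigma)=0,\qquad\sum_l\Delta_l\cdot\sigma=0 .
\end{equation}
For a cycle $\sigma$ on $\Delta_0$ define
\[
\Theta_M(\sigma)=\sum_{l\ne0}\deg\big((c_l-c_0)\cap(\Delta_l\cdot\sigma)\big).
\]
By \eqref{trivial} this vanishes for compact $\sigma$. Thus $\Theta_M$ is a
linear form on $CH_*(U)$.

\begin{proposition}\label{RR}
For every $R$-module $N$ we have $\theta(M,N)=\Theta_M(\tau(N)|_U)$.
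\end{proposition}

\begin{pf}
We may take $N=R/\mathfrak p$ with $\mathfrak p\in U$. Let $\cG$ be the structure
sheaf of the strict transform of $V(\mathfrak p)$. Its total direct image equals
$N$ up to modules of finite length, and the periodic resolution of $M$ pulls back
to a resolution of $\cC$ on $\dv f$. By the projection formula, $\theta(M,N)$ is
the difference of the Euler characteristics of the high even and odd Tor sheaves
of $\cC$ and $\cG$ on $\dv f$; compare \cite[\S5]{DK}. This difference is
additive along the filtration of $\cC$.

For $\cC_l$ we compute locally with the factorisation $(a,f/a)$, where $a$ is an
equation of $\Delta_l$. If $l\ne0$, then $a$ is regular on $\cG$ and $f/a$ kills
$\cG$. So the even Tor is $\cC_l\otimes\cG|_{\Delta_l}$ and the odd one is zero.
For $l=0$ the even Tor is zero and the odd one is
$\cC_0(-\Delta_0)\otimes\cG|_{\Delta'}$, where
$\Delta'=\sum_{l\ne0}\Delta_l\sim-\Delta_0$. By Riemann--Roch the Euler
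characteristics are $\deg c_l\cap(\Delta_l\cdot\tau(\cG))$ and
$\deg c_0\cap(\Delta'\cdot\tau(\cG))$.
\end{pf}

{\bf The compact part.}
Choose $s$ with $\fm^{s-1}\cO_\cX\subset\cO(-\Delta')$ and blow up the ideal
$(f)+\fm^s$ as well. It becomes $\cO(-E)$ for a compact divisor $E$, and
\[
\dv f=Y+E,
\]
where $Y$ is effective and $\cO(Y)\cong\cO(-E)$ is globally generated. Near $Y$
the ideal of $E$ is $\fm^s\cO_\cX$. Hence $\Delta_0-Y=E-\Delta'$ is effective,
and near $Y$ it contains the whole closed fibre. We write
$\overline\Delta_0=\Delta_0-Y$ and $\overline\Delta_l=\Delta_l$ for $l\ne0$, so
that $E=\sum\overline\Delta_l$.

Let $M'$ be a second module like $M$, with classes $c'_l$, and choose $\cX$ and
$s$ to serve both. The class $c_0'\cap[Y]$ extends $\tau(M')|_U$. With
$z=\sum c_l\overline\Delta_l$ we get
\begin{equation}\label{sym}
\theta(M,M')=\deg\,(z-c_0E)\,c_0'Y=-\deg\,(zz'+c_0c_0'EY).
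\end{equation}
The second equality is \eqref{trivial} for $M'$, applied to $z\cap[\cX]$. It
holds separately for each homogeneous part of the $c'_l$, and the last expression
is symmetric. Therefore
\begin{equation}\label{weights}
\Theta_M(\tau_iM')=\Theta_{M'}(\tau_{n+1-i}M)\qquad\text{for all }i.
\end{equation}

\section{Primitive classes and monodromy}

In this section and the next we work over an algebraically closed field $k$.

\begin{theorem}\label{prim}
Let $X$ be a connected smooth projective variety of dimension $2m\ge4$, with a
very ample class $h$. Let $x$ be the primitive component of an algebraic class in
$H^{2m}(X)$. If the self-intersection $x^2\in\Q_\ell$ is rational, then
$(-1)^mx^2\ge0$.
\end{theorem}

{\bf Cycles on divisors.}
Choose a vector bundle $\cE$ of rank at least $m$, with $\cE(-1)$ globally
generated, whose Chern character is a non-zero multiple of the given class plus a
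polynomial in $h$. By Kleiman's method \cite{Kl}, $c_m(\cE)$ is the class of a
smooth connected degeneracy locus $Z$: the sections of $\cE$ separate points and
tangent vectors, and the next degeneracy locus has codimension $2m+2$. After
scaling $x$ we may thus assume that it is the primitive component of $[Z]$.

Identify $X$ with $X\times\{0\}\subset X\times\P^1$. Let
$Y\subset X\times\P^1$ be a smooth ample divisor of bidegree $(d,a)$ that contains
$Z$. The self-intersection $\nu$ of $Z$ in $Y$ is the degree of
$c(N_{Z/X})/(1+dh)$. It does not depend on $a$, and
$(-1)^m\nu=d^m\deg Z+O(d^{m-1})$. The projection of $[Z]$ to
$H^{2m}(X\times\P^1)$ is the class $x_0+x_1H$ that solves
$(dh+aH)(x_0+x_1H)=[Z]H$, where $H$ is the point class of $\P^1$. So $x_0=x/a$,
and the projection has square $x_0\cdot[Z]=x^2/a$ on $Y$. The vanishing part of
$[Z]$ therefore satisfies
\begin{equation}\label{van}
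Z_{van}^2=\nu-x^2/a .
\end{equation}

For the rest of the section we assume that $x^2$ is rational and $(-1)^mx^2<0$.

\medskip
{\bf A net of divisors.}
Fix $d\gg0$. Let $z$ be the equation of $X$ and $y$ a general form of bidegree
$(d,d-1)$, with zero set $Y'$. Put $D=X\cap Y'$. Enlarging $k$, take $g_0$ generic
among the forms of bidegree $(d,d)$ that vanish on $Z$, and then $g_1$ generic
among all forms of this bidegree. Let $S$ be the plane spanned by $zy,g_0,g_1$,
blown up at $o=[zy]$. Let $E$ be the exceptional curve and $C$ the strict
transform of the line from $o$ to $[g_0]$. Near $E=\{t=0\}$ the family of divisors
reads
\[
zy+tg_s=0,\qquad g_s=g_0+sg_1 .
\]
Its vanishing cohomology is an orthogonal local system $\cV$ on an open part of
$S$. Let $V$ be the stalk at a geometric generic point of the germ of $C$ at
$C\cap E$, and put $\zeta=Z_{van}\in V$. Let $S'\to S$ be the normal double cover
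defined by $\det\cV$, and $E'$ the preimage of $E$.

\begin{lemma}\label{local}
\begin{enumerate}[\rm(i)]
\item The curve $E'$ is smooth and connected, $S'$ is smooth along it, and
$E'^2=-2$. On a punctured neighbourhood of $E'$ the sheaf $\cV$ is lisse, with
tame unipotent monodromy $\exp N$ around $E'$.
\item There is a decomposition $V=V_0\perp K\perp(V_-\oplus V_+)$, with $V_\pm$
isotropic and non-zero and $\dim K\ge3$, such that $N$ maps $V_+$ isomorphically
to $V_-$ and kills the other summands. The Zariski closure $G$ of the local
monodromy group at $o$ is the pointwise stabiliser of $V_0\oplus V_-$ in $O(V)$.
\item We can arrange that $\zeta\in V_0\oplus K$. Its component in $K$ has square
$\nu-x^2$.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) The divisors $B_s=D\cap\{g_s=0\}$ form a Lefschetz pencil on $D$, with $B_0$
smooth. Where $B_s$ is smooth, blowing up $z=t=0$ gives a semistable family with
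special fibre $\widetilde X\cup_DY'$. Here $\widetilde X$ is the blow-up of $X$
along $B_s$. It is the divisor $(z/t)\,y+g_s=0$ of bidegree $(d,1)$ in
$X\times\P^1$. So the monodromy around $E$ is tame and unipotent.

Let $T$ be the strict henselisation of $S$ at a point of $E$ where $B_s$ has a
node. By the splitting lemma, the family has near this node an equation
\[
z'y'+t\Big(\sum_{i=1}^{m-1}x_ix_i'+x_0^2+bx_0+c\Big)=0,\qquad b,c\in\cO(T),
\]
and for $t\ne0$ it is smooth elsewhere. Let $T'\to T$ be the double cover
$x_0^2+bx_0+c=0$. The total space of the pencil $B_s$ is smooth, so the divisor
$t=0$ of $T'$ is regular, and so is $T'$. By the Picard--Lefschetz formula
\cite[XV]{SGA}, which includes characteristic $2$, inertia along the discriminant
acts through the character of $T'/T$, by a reflection. Hence $\cV$ is lisse on
$T'\setminus\{t=0\}$, and $\det\cV$ is trivial on $T'$ but not on $T$. Thus $T'$ is
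the germ of $S'$, and (i) follows.

(ii) A cover that is tame along $E'$ and unramified elsewhere near $E'$ has a
smooth reduced preimage of $E'$. So the local monodromy group at $o$ equals the
image of the decomposition group of $E$, and it commutes with $N$.

The weight spectral sequence \cite{RZ} and the Lefschetz theorems show that
$N^2=0$, and that $V_-=\im N$ is the vanishing cohomology of $D\subset X$, which is
not zero. They also identify $\ker N/\im N$, up to the constant summand
$H^{2m}(X\times\P^1)$, with the homology of
\[
H^{2m-2}(D)\lra H^{2m}(\widetilde X)\oplus H^{2m}(Y')\lra H^{2m}(D).
\]
Hence $\ker N/\im N=V_0\perp K$, where $V_0$ is constant along $E$ and $K$ is the
vanishing cohomology of $\widetilde X$, that is, of $B_s\subset D$.

The linear system of all sections of degree $d$ of $D$ has infinite monodromy on
$K$: by the same spectral sequence, a degeneration into two components gives a
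non-trivial unipotent element. By Theorem \ref{deligne} the closure is $O(K)$. The
group of our pencil is normal in it and contains a reflection. So $G$ maps onto
$O(K)$.

Lift $V_0$ and $K$ to $\ker N$. The punctured germ of the plane at $o$ is simply
connected, so $G$ is generated, as an algebraic group, by Picard--Lefschetz
reflections. These commute with $N$ and fix the summand $V_0$ of $\ker N/\im N$.
Their vectors therefore lie in $K\oplus V_-$. Thus $G$ lies in the asserted
stabiliser, which is $O(K)\ltimes\exp\fu$ with
\[
\fu=(K\wedge V_-)\oplus\textstyle\bigwedge^2V_-\subset\bigwedge^2V=\mathfrak{so}(V).
\]
For a suitable lift of $K$, the group $G$ contains the Levi factor $O(K)$. Its Lie
algebra then meets $K\wedge V_-$ in $K\wedge I$, for a subspace $I\subset V_-$. Now
$G$ acts trivially on $(K\oplus V_-)/(K\oplus I)$, so the vectors of all
reflections in $G$ lie in $K\oplus I$. Hence $(g-1)V\subset K\oplus I$ for all
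$g\in G$, and $g=\exp N$ gives $I=V_-$. As $K\wedge V_-$ generates $\fu$, the group
$G$ is the whole stabiliser.

(iii) Over $C$, the cycle $Z$ specialises to $Z\times\{0\}\subset\widetilde X$, which
misses $D$. By \eqref{van} with $a=1$, its component in $K$ has square $\nu-x^2$,
while $\zeta^2=\nu-x^2/d$. So both components of $\zeta$ in $\ker N/\im N$ are
non-zero. We can choose new lifts of $V_0$ and $K$ with $\zeta\in V_0\oplus K$, and
then choose $V_+$.
\end{pf}

For the monodromy of complex hypersurfaces through a fixed subvariety, compare
\cite{DF}.

\begin{lemma}\label{line}
On $S'$ the sheaf $\cV$ is lisse near the preimage of $C\setminus E$. The monodromy
group of $C$ fixes $\zeta$, and its Zariski closure contains $SO(\zeta^\perp)$.
\end{lemma}

\begin{pf}
For a divisor through $Z$ it is $2m+2$ conditions to be singular at a given point
outside $Z$, and $m+1$ conditions at a given point of $Z$. In both cases the general
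singular point is an ordinary double point, and for $d\gg0$ the conditions at two
points are independent. So, outside codimension two, each member of the system has
at most one singular point, an ordinary double point. In particular this holds
along $C\setminus E$. The local monodromy group of $S$ at such a point fixes a
hyperplane of $V$ pointwise. It is thus trivial or generated by a reflection, and
it is killed on $S'$.

The same count shows that the system embeds the blow-up of $X\times\P^1$ along $Z$
in such a way that the generic pencil is a Lefschetz pencil. (The hyperplanes
tangent at a point of the exceptional divisor have codimension at least two.) A
general hyperplane section is the blow-up of a smooth $Y$ along $Z$. Its ambient
classes are spanned by $H^{2m}(X\times\P^1)$ and the classes supported on its
exceptional divisor, so its vanishing cohomology is $\zeta^\perp$. The monodromy
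contains $\exp N\ne1$, hence is dense in $O(\zeta^\perp)$ by Theorem \ref{deligne}.
The group of $C$ is normal in it and also contains $\exp N$.
\end{pf}

{\bf Harmonic tensors.}
Extend the coefficients to $\overline\Q_\ell$ and scale the intersection form
$(\,,)$ of $V$ so that $(\zeta,\zeta)=1$. Then $\zeta=\alpha e_0+\beta e_1$ with unit
vectors $e_0\in V_0$ and $e_1\in K$. Our assumption on $x^2$ says that
\begin{equation}\label{wrong}
\beta^2=\frac{\nu-x^2}{\nu-x^2/d}>1\quad\text{and}\quad\alpha^2=1-\beta^2<0
\quad\text{are rational.}
\end{equation}
Complete $e_0$ and $e_1$ to orthonormal bases of $V_0$ and $K$. Take a basis of
$V_-$ in which $N\in\bigwedge^2V_-$ has the standard symplectic form, and the dual
basis of $V_+$. Together they give a $\Q$-structure on $V$. They also give a
{\em Euclidean form}, for which the whole basis is orthonormal; transposes refer to
it. The operators $N$ and $N^t$ generate a group $SL_2$, whose weight operator
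$\mathsf h$ is $\pm1$ on $V_\pm$. It commutes with the stabiliser
$Sp\subset GL(V_-)\subset O(V)$ of $N$.

For even $j$, let $W\subset V^{\otimes j}$ be the space of traceless symmetric
tensors, $\cW$ the corresponding local system and $\cF$ its intersection complex on
$S'$. Let $W_0\subset W$ be the invariants of $O(K)\times SL_2\times Sp$. The two
forms on $V$ differ by an element of $SL_2\times Sp$, so they agree on $W_0$.

Let $X_a$ be the basis of $K\wedge V_-$ formed by wedges of basis vectors, and put
$r=\dim K$. A matrix computation gives $\sum[X_a,X_a^t]=-r\mathsf h$. The map
$X\mapsto[X^t,N]$ has square $-1$ on $K\wedge V_-$ and permutes the $X_a$ up to sign.
With $Y_a=[X_a^t,N]$ we get $\sum[X_a,Y_a]=2rN$. On $W$ we define
\[
Q=1+\frac1r\sum_aX_aX_a^t .
\]
This operator is rational, and it is symmetric and positive definite for the
Euclidean form.

\begin{lemma}\label{casimir}
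The operator $Q$ preserves $W_0$. Each $u\in W_0$ defines a class
$[u]\in H^2_{E'}(S',\cF)$ with residue $u$. Its image in $H^2(E',\cF)$, the space of
coinvariants of $G^\circ$ in $\ker N\subset W$, is the class of $-2Qu$.
\end{lemma}

\begin{pf}
Let $\iota$ be the inclusion of the complement of $E'$. Near $E'$ we have
$\cF=\iota_*\cW$, and the monodromy group has closure $G^\circ$. So
$H^2_{E'}(\cF)=H^0(E',R^1\iota_*\cW)=(\coker N)^{G^\circ}$. The vector $u$ is invariant
in $\coker N$, because $\fu u$ has negative weight. The map to $H^2(E',\cF)$ is the
Leray differential $d_2$.

Put $\G_a=\exp(\overline\Q_\ell N)$ and $\overline G=G^\circ/\G_a$. Along $E'$, the
complex $R\iota_*\cW$ is associated with the complex $R\Gamma(\G_a,W)$ of
representations of $\overline G$, since the natural map is an isomorphism on stalks.
So $d_2u$ is the pull-back of the Hochschild--Serre transgression of $u$, an element
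of $H^2(\overline G,\ker N)=H^2(\fu/N,\ker N)^{SO(K)}$. This element is represented by
\[
\partial\kappa(X,Y)=X\kappa(Y)-Y\kappa(X)-\kappa([X,Y]),
\]
where $\kappa:\fu\to W$ is an $O(K)$-equivariant map of weight $2$ with $\kappa(N)=u$
and $N\kappa(X)=Xu$. From $Nu=0$ we find $\kappa(Y_a)=-X_a^tu$ and
$\kappa(X_a)=Y_a^tu$. On the $2$-cycle $\omega=\sum X_a\wedge Y_a$ of $\fu/N$ this
gives
\[
\partial\kappa(\omega)=-\sum_a(X_aX_a^t+Y_aY_a^t)u-2ru=-2rQu .
\]
In particular $Qu\in\ker N$. As $Q$ commutes with $\mathsf h$, $O(K)$ and $Sp$, we
have $Qu\in W_0$.

Next, $H^2(\overline G,\overline\Q_\ell)$ has dimension one. Indeed, with
$\fz=\bigwedge^2V_-/N$, the invariant $2$-cochains are
$\bigwedge^2V_-^\vee\oplus\bigwedge^2\fz^\vee$. The differential embeds $\fz^\vee$ as a
hyperplane in the first summand, and it is injective on the second summand. Hence the
pull-back $H^2(\overline G,\overline\Q_\ell)\to H^2(E',\overline\Q_\ell)$ is a constant
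times evaluation on $\omega$. For the trivial representation we have $d_2(1)=E'^2=-2$
and $\partial\kappa(\omega)=-2r$, so the constant is $1/r$. Applying this to
$\psi\circ\partial\kappa$, for each invariant linear form $\psi$ on $\ker N$, gives
$\psi(d_2u)=-2\psi(Qu)$.
\end{pf}

Let $v\in W$ be the orthogonal projection of $\zeta^{\otimes j}$, and let $v'\in W_0$
be the projection of $v$ to the $O(K)$-invariants.

\begin{lemma}\label{growth}
The numbers $\lambda_j=(Q^{-1}v',v')/(v,v)$ are rational and tend to $+\infty$ as
the even integer $j$ grows.
\end{lemma}

\begin{pf}
Expand $(\alpha e_0+\beta e_1)^{\otimes j}$. Since $-1\in O(K)$ and $j$ is even, only
even powers of $\alpha$ and $\beta$ survive in $v'$. So $v'$ is rational by
\eqref{wrong}. Let $v_0\in W_0$ be the projection of $e_0^{\otimes j}$. Then
$(v,v)=(v_0,v_0)$ is a positive rational number, and $Qv_0=v_0$. As $Q$ is positive
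definite,
\[
\lambda_j\ge\Big(\frac{(v,v_0)}{(v_0,v_0)}\Big)^2
=\Big(\int\big(\alpha+\sqrt{\alpha^2-1}\;\sigma_1\big)^j\,d\sigma\Big)^2 .
\]
The equality is Laplace's formula for the zonal spherical harmonic. The integral is
the average over the real unit sphere in $\R^{\dim V-1}$, and it is a rational
polynomial in $\alpha^2$. For $\alpha^2=-b^2$, with $b>0$, it equals
$\pm\int(b+\sqrt{1+b^2}\,\sigma_1)^jd\sigma$, which grows exponentially.
\end{pf}

\begin{pf}[Proof of Theorem \ref{prim}]
Let $C'$ be a component of the preimage of $C$ in $S'$. It meets $E'$ transversally
in $\mu$ points, where $\mu$ is $1$ or $2$. Resolve the singularities of $S'$ and of
$C'$; this does not affect a neighbourhood of $E'$.

By blowing up general points we can lower $C'^2$ at will, and attach to $C'$ a chain
of rational curves $F_i$ with any self-intersections $\le-2$. There is then a unique
$\Q$-divisor $\Gamma=C'+\sum\gamma_iF_i$ orthogonal to all $F_i$, and
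$\Gamma\cdot C'=C'^2+\gamma_1$. By the Hirzebruch--Jung continued fraction expansion,
$\gamma_1$ can be any rational number in $[0,1)$, the value $0$ corresponding to the
empty chain. So $\Gamma\cdot C'$ takes every sufficiently negative rational value. By
Lemma \ref{growth} we can choose first $j$ and then the blow-ups so that
\[
\lambda_j>1,\qquad\Gamma\cdot C'=-\mu^2\lambda_j/2 .
\]
The curve $\Sigma=E'\cup C'\cup\bigcup F_i$ is negative definite, because the chain is
and $E'^2\,\Gamma^2-(E'\cdot\Gamma)^2=\mu^2(\lambda_j-1)>0$.

By Lemma \ref{line}, $\cF$ is a sheaf near $\Sigma$, lisse outside $E'$, and $v$ is a
section of it on the support of $\Gamma$. Put $u=\frac\mu2Q^{-1}v'$ and consider the
non-zero class
\[
[\Gamma]\,v+[u]\in H^2_\Sigma(\cF).
\]
We restrict it to the components of $\Sigma$. On $F_i$ we get $(\Gamma\cdot F_i)v=0$.
On $E'$ we get $\mu v-2Qu=\mu(v-v')$, which is zero in the coinvariants. (If $\mu=2$,
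the two points contribute equally, as $O(K)$ and $SO(K)$ have the same invariants in
symmetric tensors.) Finally, the invariants of $SO(\zeta^\perp)$ in $W$ are the
multiples of $v$. So $H^2(C',\cF)$ is a line, detected by pairing with $v$, and there
we get
\[
(\Gamma\cdot C')(v,v)+\mu(u,v)=(\Gamma\cdot C'+\mu^2\lambda_j/2)\,(v,v)=0 .
\]
Since $H^2(\Sigma,\cF)$ is the direct sum over the components, this contradicts Lemma
\ref{purity}.
\end{pf}

\section{Hodge--Riemann relations with real coefficients}

Harmonic projection does not obviously preserve algebraic classes, so we pass to
Andr\'e's {\em motivated} classes \cite{An}. For smooth projective $X$ over $k$, let
$\cM(X)\subset\bigoplus H^{2i}(X)$ be the smallest system of graded $\Q$-algebras that
contains the algebraic classes and is stable under pull-back, push-forward and the
operators $\Lambda$ of ample classes. Put $\cR=\cM(\Spec k)\subset\Q_\ell$. Let
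$\cT\subset\cR$ be the set of all finite sums of numbers $\langle a,a\rangle$, with
$a\in\cM(X)$ and any $X$ and $L$. It contains the squares and is closed under sums and
products.

\begin{proposition}\label{phi}
There is a ring homomorphism $\varphi:\cR\to\R$ that is non-negative on $\cT$.
\end{proposition}

\begin{pf}
In characteristic zero, Hodge theory gives $\cR=\Q$ and $\cT=\Q_{\ge0}$. So let $k$ have
characteristic $p$. We claim that {\em each $t\in\cT$ equals $(-1)^mx^2$ for some $X$ and
$x$ as in the first two sentences of Theorem \ref{prim}}. Specialisation does not change
$t$, so we may assume for this that $k=\overline\F_p$. Then the K\"unneth projectors are
algebraic \cite{KM}.

Call a homogeneous algebraic class $\delta$ on a connected polarised variety a
{\em denominator} if $L\delta=0$ and $\langle\delta,\delta\rangle\in\Q_{>0}$. Exterior
products of denominators are denominators. We first show that for each motivated $a$
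there is a denominator $\delta$ with $a\otimes\delta$ algebraic. This property is stable
under sums, products, pull-back and push-forward. Let $H^\pm$ be the parts of positive
and negative weight in the even cohomology of a variety of dimension $q>0$, and let
$\lambda=\bigoplus L^{q-2i}:H^-\to H^+$. On even cohomology, $\Lambda$ is a rational
polynomial in $L$, $\lambda^{-1}$ and the K\"unneth projectors. So it suffices to treat
the class of the correspondence $\lambda^{-1}$, and we do this by Cramer's rule.

Over $\overline\Q_\ell$ choose a basis $e_1,\dots,e_r$ of $H^+$, adapted to the Lefschetz
decomposition, with $\lambda=\sum e_i\otimes e_i$. Then
$\lambda^{-1}=\sum e_i^\vee\otimes e_i^\vee$, where $e_i^\vee$ is the Poincar\'e dual basis
of $H^-$. The classes $\lambda$ and $\pi=\sum e_i^\vee\otimes e_i$ are algebraic. Put
$\omega=e_1\wedge\dots\wedge e_r$ and $\delta=\omega\otimes\omega$. Antisymmetrising in two
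sets of $r$ factors turns $\lambda^{\otimes r}$ into $\delta$, and
$\pi\otimes\pi\otimes\lambda^{\otimes(r-1)}$ into $\lambda^{-1}\otimes\delta$, up to non-zero
rational factors. So both classes are algebraic. We have $L\omega=0$ because $L$ is a
nilpotent endomorphism of $H^+$. The matrix $\langle e_i,e_j\rangle$ is diagonal with
entries in $\Q^\times$, so $\langle\delta,\delta\rangle=\langle\omega,\omega\rangle^2$ lies
in $\Q_{>0}$. Thus $\delta$ is a denominator.

Using the Lefschetz decomposition and clearing denominators, we can now write
$t=\sum t_i\langle a_i,a_i\rangle$, with $t_i\in\Q_{>0}$ and algebraic classes $a_i$ of
weights $w_i$ that are killed by $L$. After exterior multiplication with point classes,
all $a_i$ live on one connected variety $X_1$. For large $s\equiv\dim X_1\pmod2$, choose
pairwise orthogonal primitive algebraic classes $b_i$ of weights $-w_i$ on $(\P^1)^s$, with
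$\langle b_i,b_i\rangle=(w_i+1)t_i$. This is possible because a positive definite rational
form of rank at least $4$ represents every positive rational number. The class
$\sum a_i\otimes b_i$ is algebraic of middle degree. Its primitive component $x$ is its
projection to the $SL_2$-invariants, and the Clebsch--Gordan rule gives
\[
(-1)^mx^2=\langle x,x\rangle
=\sum_i\frac{\langle a_i,a_i\rangle\langle b_i,b_i\rangle}{w_i+1}=t .
\]
This proves the claim.

Theorem \ref{prim} now shows that $-1\notin\cT$. Moreover the class $Z_{van}$ in
\eqref{van} is motivated and primitive, so $(-1)^m(\nu-x^2/a)\in\cT$. Hence for each
$t\in\cT$ there is an integer $c$ with $c-t\in\cT$. As $\cR=\cT-\cT$, the set $\cT$ is a
proper archimedean preordering of $\cR$. By the Kadison--Dubois theorem
\cite[Chapter 5]{Ma}, such a preordering is non-negative under some homomorphism to $\R$.
\end{pf}

Let $\cH(X)$ be the quotient of $\cM(X)\otimes_\varphi\R$ by the radical of the intersection
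pairing. These graded algebras inherit pull-backs, push-forwards and cycle classes, with the
usual formulas, and $\int$ takes a zero-cycle to its degree.

\begin{theorem}\label{HR}
We have $\dim\cH^i(X)\le\dim H^{2i}(X)$, and $\cH(X)$ is polarised by every positive real
combination of ample classes.
\end{theorem}

\begin{pf}
For a rational ample class, $\langle\,,\rangle$ is positive semi-definite on
$\cM(X)\otimes_\varphi\R$ by Proposition \ref{phi}, and it has the same radical as the
intersection pairing. Gram determinants of size greater than $\dim H^{2i}(X)$ vanish in
$\cR$. This gives the bound, and the theorem for rational classes.

For $L=\sum t_jD_j$, with $t_j>0$ and $D_j$ smooth very ample divisors, we use the usual
induction on $q=\dim X$. Suppose that $a\in\cH^i(X)$, $2i<q$ and $L^{q-2i}a=0$. Then each
$a|_{D_j}$ is primitive and $\sum t_j\int_{D_j}a^2L^{q-1-2i}=0$. So $a|_{D_j}=0$, hence
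$D_ja=0$ and $a=0$. The form $\langle\,,\rangle$ is thus defined and non-degenerate on the
whole convex cone, and it is definite by continuity.
\end{pf}

\section{The harmonic class of a module}

We return to the module $M$ of section 3. As in Gabber's proof of the non-negativity of
intersection multiplicities \cite{Be}, we first reduce to a ring for which alterations exist.

\begin{lemma}
It suffices to prove the Main Theorem when $P$ is essentially of finite type over a complete
discrete valuation ring, both rings having the same algebraically closed residue field $k$.
\end{lemma}

\begin{pf}
After a flat local extension that preserves lengths, $P$ is complete with algebraically closed
residue field. Write $P=\Omega[[x_0,\dots,x_n]]/(g)$, where $\Omega$ is a complete discrete
valuation ring and $g(0)$ is a uniformiser. The high Tor modules of $M$ with itself are the
homology of the $2$-periodic complex $F=(A,B)\otimes(A,-B)$ of free $P$-modules. That $M$ is
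locally free on $U$ means that for some $s$ all $x_i^s$ are null-homotopic on $(A,B)$. They are
then null-homotopic on $F$, and
\[
H(F)\cong\im\big(H(F/(x_0^{2s},\dots,x_n^{2s}))\lra H(F/(x_0^s,\dots,x_n^s))\big).
\]
Indeed, for one variable $x$ the map $F\to F/x^s$ is split up to homotopy, and
$F/x^{2s}\to F/x^s$ factors through it in the derived category; now iterate. So $\theta(M,M)$
depends only on the data modulo a high power of the maximal ideal. Apply Artin approximation
\cite[1.10]{Ar2} to $g,f,A,B$ and the homotopies, subject to their identities modulo $g$. We
obtain such data, with the same value of $\theta$, over an \'etale neighbourhood of the origin
in $\Spec\Omega[x_0,\dots,x_n]$.
\end{pf}

Being the blow-up of an $\fm$-primary ideal, $\cX$ carries an ample divisor $L_1$ with compact
support. We keep the same names for pull-backs. Call a divisor class $\xi$ on a projective
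$k$-variety over $\cX$ {\em dominated} if $cL_1\pm\xi$ are nef for some $c>0$.

\begin{lemma}\label{alter}
There is a projective alteration $\widetilde\cX\to\cX$, with $\widetilde\cX$ regular, whose
closed fibre is a strict normal crossing divisor $\bigcup_{i\ge1}E_i$, and such that $c_l$ is a
polynomial in dominated classes on each $E_i$ that maps into $\Delta_l$.
\end{lemma}

\begin{pf}
Normalise $\cX$, and let $T$ be an irreducible component of the closed fibre of $\Delta_l$.
General hypersurfaces of high degree cut the flag bundle of $\cC_l|_T$ down to a finite surjective
$T'\to T$ \cite[Lemma 3.1]{KV}. On $T'$ the class $c_l$ is a polynomial in divisor classes, and
these are dominated because $L_1$ is ample there.

In the absolute integral closure of $\cX$, an integral closed subscheme lying over $T$ is normal
with algebraically closed function field. So its map to $T$ lifts to $T'$. By a limit argument the
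lift exists already in the normalisation of $\cX$ in a finite normal extension. By going-down and
conjugacy it then exists for every component of the preimage of $T$. Take one extension that serves
all $l$ and $T$, and apply de Jong's theorem \cite[4.1, 6.5]{dJ} to the resulting cover. Each $E_i$
that maps into $\Delta_l$ then maps to some $T'$.
\end{pf}

{\bf The complex of the double locus.}
Let $\delta$ be the degree of the alteration. On $\widetilde\cX$ write $E=\sum_{i\ge1}b_iE_i$ and
$L_1=-\sum_{i\ge1}a_ib_iE_i$; all $b_i$ are positive. We put $E_0=Y$, $b_0=1$ and $a_0=0$. As divisor
classes,
\begin{equation}\label{rel}
\sum_{i\ge0}b_iE_i=0,\qquad\sum_{i\ge0}a_ib_iE_i=-L_1 .
\end{equation}
The divisor $Y$ may be singular, but its class is nef, and that is enough. For a non-empty set $I$
of positive indices let $E_I=\bigcap_{i\in I}E_i$ and
\[
\cH_I=\cH(E_I),\qquad\cH_{I\cup\{0\}}=\cH(E_I)/\ker Y,
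\]
the latter with the pairing $\int xyY$. By Theorem \ref{HR} and Lemma \ref{descent}, each of these
spaces $\cH_I$ is polarised, of degree $n+1-|I|$, by all positive real combinations of ample classes.
There are restriction maps $\cH_I\to\cH_{I\cup\{j\}}$ and adjoint Gysin maps $g_j$. For $j=0$ they are
the projection and multiplication by $Y$. Maps for different indices commute, and both composites for
the index $j$ are multiplication by $E_j$.

We regard elements of $\bigoplus_{|I|\ge2}\cH_I$ as alternating cochains, and weight the pairing on
$\cH_I$ by $\prod_{i\in I}b_i$. Let $\rho$ be the \v Cech differential. Its transpose is
$(\gamma x)_I=\sum_jb_jg_j(x_{jI})$. We have $\rho^2=\gamma^2=0$, and
$\rho\gamma+\gamma\rho=\sum b_jE_j=0$ on the terms with $|I|\ge3$. Put
\[
\mathbf K=\bigoplus_{|I|\ge2}\cH_I\otimes\R[t]/(t^{|I|-1}),\qquad d=t\rho+\gamma ,
\]
where the second factor is the cohomology of $\P^{|I|-2}$. This imitates Steenbrink's complex for the
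vanishing cohomology \cite{St}. For an ample class $L$ on $\widetilde\cX$, the operators $L$ and $t$
give an action of $SL_2\times SL_2$, and $\mathbf K$ is polarised by $L+t$, of degree $n-1$. The operator
$d$ is self-adjoint for $\int$, commutes with $L$ and $t$, raises both weights by one, and satisfies
$d^2=0$. The following is the key observation of Deligne and M.~Saito on such complexes \cite{Sa,GN}.

\begin{lemma}\label{laplace}
The orthogonal projection $\Pi$ onto $\ker d\cap\ker d^\dagger$ commutes with $SL_2\times SL_2$.
\end{lemma}

\begin{pf}
If $d\ne0$, it generates a copy of $\R^2\otimes\R^2$ in $\End\mathbf K$, which contains
$d^\dagger=-*^{-1}d\,*$. The symmetric square of $\R^2\otimes\R^2$ is the sum of a trivial representation
and an irreducible one, generated by the square of the highest vector. The anticommutator kills the
latter, since $d^2=0$. So $dd^\dagger+d^\dagger d$ is invariant.
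\end{pf}

{\bf The index formula.}
Write $\overline\Delta_l=\sum_im_{il}E_i$, so that $\sum_lm_{il}=b_i$, and put
\[
y_i=\frac1{b_i}\sum_lm_{il}\,c_l\in\cH(E_i)\quad(i\ge1),\qquad y_0=c_0 .
\]
The class $y_0$ makes sense in every $\cH_I$ with $0\in I$. Indeed, a component $E_i$ that meets $Y$ maps
into $\Delta_0$, and if $E_i$ misses $Y$ then $\cH_I=0$ whenever $I\supset\{0,i\}$. The {\em class of $M$}
is the element $w\in\mathbf K$, concentrated in the terms with $|I|=2$, given by
\[
w_{ij}=y_j-y_i .
\]
Clearly $dw=0$. The next formula should be compared with Example \ref{curves}.

\begin{proposition}\label{index}
We have
\[
\delta\cdot\theta(M,M)=-\sum_{0\le i<j}b_ib_j\int(y_i-y_j)^2=-\int w\cdot w ,
\]
and $L_1w$ lies in the image of $d$.
\end{proposition}

\begin{pf}
For $i\ge1$, the relation \eqref{trivial} with $\sigma=[E_i]$ reads
\begin{equation}\label{balance}
\sum_{j\ge0}b_jE_jy_j=0\quad\text{in }\cH(E_i),
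\end{equation}
where $E_jy_j$ stands for $g_j(y_j)$ if $j\ne i$. By restriction it holds in every $\cH_I$. Now
\[
\int w\cdot w=\sum_{i\ge0}b_i\sum_{j\ne i}b_j\int_{\cH_{ij}}y_i\,(y_i-y_j).
\]
For $i\ge1$ the inner sum is $\int_{E_i}y_i\sum_jb_jE_j(y_i-y_j)$, which vanishes by \eqref{rel} and
\eqref{balance}. For $i=0$ it is the degree of $(c_0E-z)c_0Y$ on $\widetilde\cX$. By \eqref{sym} this is
$-\delta\,\theta(M,M)$.

Next put $x_{hij}=a_hw_{ij}+a_iw_{jh}+a_jw_{hi}$. From $\rho w=0$ we get $\rho x=0$. The formula gives zero
for $h=i$ and $h=j$, so that
\[
(\gamma x)_{ij}=\sum_ha_hb_hE_h\,w_{ij}+a_i\sum_hb_hE_h(y_h-y_j)+a_j\sum_hb_hE_h(y_i-y_h).
\]
By \eqref{rel} and \eqref{balance} this is $-L_1w_{ij}$. Hence $L_1w=-d(x\otimes1)$.
\end{pf}

If $L_1$ were ample on $\widetilde\cX$, the harmonic class $\Pi w$ would be killed by $L_1$ and we would be
done. But $L_1$ is only nef. So we fix an ample class $\eta$ and polarise by $L=L_1+\varepsilon\eta$, with
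rational $\varepsilon>0$.

\begin{lemma}\label{small}
As $\varepsilon\to0$, the norm $\|w\|$ stays bounded and $\|\varepsilon\eta\,w\|$ tends to zero.
\end{lemma}

\begin{pf}
We work in the summand of $\cH_{ij}$ that belongs to one connected component. It is an algebra, polarised of
degree $q=n-1$, and its part of degree zero is spanned by $1$. If $\xi$ is dominated, then $L\pm\xi/c$ are
ample for a constant $c$ independent of $\varepsilon$. By Lemmas \ref{schwarz} and \ref{alter}, multiplication
by $w_{ij}$ has bounded operator norm. It remains to estimate $1$ and $\xi=\varepsilon\eta$. The number
$\|1\|^2=\int L^q/q!$ is bounded. Splitting off the primitive part of $\xi$ gives
\[
(q-1)!\,\|\xi\|^2=q\,\frac{(\int\xi L^{q-1})^2}{\int L^q}-(q-1)\int\xi^2L^{q-2}
\le q\int\xi L^{q-1}=O(\varepsilon),
\]
because $\xi$ and $L-\xi$ are nef.
\end{pf}

\begin{pf}[Proof of the Main Theorem]
Let $w^j$ be the part of $w$ of degree $j$, and put $h^j=\Pi w^j$. The classes $w^j$ are closed and $d$ is
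self-adjoint. So Proposition \ref{index} gives, for each $\varepsilon$,
\[
-\delta\cdot\theta(M,M)=\sum_j\int h^j\cdot h^{n-1-j}.
\]
By Lemma \ref{laplace}, $h^j$ is invariant under the second $SL_2$, has weight $2j-n+1$ for the first, and
satisfies $Lh^j=\Pi(Lw^j)=\Pi(\varepsilon\eta\,w^j)$. By Lemma \ref{small}, $\|h^j\|$ is bounded and
$\|Lh^j\|\to0$.

In negative weight we have $\|h^j\|\le\|Lh^j\|$. As $|\int xy|\le\|x\|\,\|y\|$, all terms with $2j\ne n-1$ tend
to zero. For even $n$ this shows that $\theta(M,M)=0$.

For $n=2m-1$ there remains $h=h^{m-1}$, of weight zero. Write $h=h'+h''$, with $h'$ primitive and $h''$ orthogonal
to the primitive classes. Then $\|h''\|\le\|Lh\|$, and
\[
(-1)^{m-1}\int h\cdot h\ \ge\ \|h'\|^2-\|h''\|^2\ \ge\ -\|Lh\|^2 .
\]
In the limit we obtain $(-1)^m\theta(M,M)\ge0$.
\end{pf}

\section{Consequences}

Let $R$ be an isolated hypersurface singularity, and identify the rational Grothendieck group of $R$-modules with
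$\bigoplus CH_i(R)$ by means of $\tau$. Together with the Main Theorem, the next corollary gives all parts of
Conjectures 3.1 and 3.4 of Dao and Kurano \cite{DK}. The vanishing for $\dim M+\dim N\le n$ was proved in
\cite{BMTW}, and the complex case of the corollary in \cite{BW}.

\begin{corollary}
Let $n=2m-1$.
\begin{enumerate}[\rm(i)]
\item If $\alpha\in CH_i(R)$ and $i\ne m$, then $\theta(\alpha,-)=0$.
\item If $\dim M\le n/2$, then $\theta(M,N)=0$ for all $N$.
\item If $M$ is maximal Cohen--Macaulay, then $\theta(M^*,N)=(-1)^{m-1}\theta(M,N)$.
\end{enumerate}
\end{corollary}

\begin{pf}
Part (i) is trivial for $n=1$. For $n\ge3$, formula \eqref{weights} extends bilinearly and gives
$\theta(\alpha,\alpha)=0$. An isotropic vector of a semi-definite form lies in its radical, so (i) follows. For (ii)
note that $\tau_m(M)=0$. For (iii) note that $\tau_m(M)|_U=\ch_{m-1}(M)\cap[U]$, which changes by $(-1)^{m-1}$ under
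duality.
\end{pf}

The stable Ext modules of $(M,N)$ are the stable Tor modules of $(M^*,N)$, with the parity reversed. So the inequality
has a form in which no sign appears.

\begin{corollary}
Every maximal Cohen--Macaulay module on an isolated hypersurface singularity satisfies
\[
\length\Ext^1_R(M,M)\le\length\underline{\End}_R(M),
\]
where $\underline{\End}$ denotes endomorphisms modulo those that factor through a free module. Equality holds if and
only if $\theta(M,N)=0$ for all $N$.
\end{corollary}

\begin{pf}
The difference of the two sides is $-\theta(M^*,M)$. This is zero for even $n$, and it equals $(-1)^m\theta(M,M)$ for
$n=2m-1$.
\end{pf}

\begin{remark}
In characteristic zero, Brown and Walker also show that $\theta(M,M)=0$ forces the Chern character of $M$ in periodic
cyclic homology to vanish. We do not obtain an $\ell$-adic analogue of this. For cones it would say that numerical and
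homological equivalence agree on smooth hypersurfaces in positive characteristic, and our algebras $\cH(X)$ see only
intersection numbers.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, {\em Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem{Ar1} M.~Artin, {\em Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962).

\bibitem{Ar2} M.~Artin, {\em Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Be} P.~Berthelot, {\em Alt\'erations de vari\'et\'es alg\'ebriques (d'apr\`es A.~J.~de Jong)}, S\'eminaire Bourbaki, Exp. 815, Ast\'erisque 241 (1997).

\bibitem{BMTW} M.~K.~Brown, C.~Miller, P.~Thompson, M.~E.~Walker, {\em Adams operations on matrix factorizations}, Algebra Number Theory 11 (2017); arXiv:1610.09907.

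\bibitem{BW} M.~K.~Brown, M.~E.~Walker, {\em Standard conjecture $D$ for matrix factorizations}, Adv. Math. 366 (2020); arXiv:1905.04626.

\bibitem{BvS} R.-O.~Buchweitz, D.~van Straten, {\em An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. 12 (2012); arXiv:1103.5574.

\bibitem{Ca} E.~Cattani, {\em Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008); arXiv:0707.1352.

\bibitem{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, {\em $L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).

\bibitem{CW} O.~Celikbas, M.~E.~Walker, {\em Hochster's theta pairing and algebraic equivalence}, Math. Ann. 353 (2012); arXiv:1011.4886.

\bibitem{Dao} H.~Dao, {\em Decent intersection and Tor-rigidity for modules over local hypersurfaces}, Trans. Amer. Math. Soc. 365 (2013); arXiv:math/0611568.

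\bibitem{DK} H.~Dao, K.~Kurano, {\em Hochster's theta pairing and numerical equivalence}, J. K-Theory 14 (2014); arXiv:1208.6083.

\bibitem{dJ} A.~J.~de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{WeilI} P.~Deligne, {\em La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{WeilII} P.~Deligne, {\em La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{SGA} P.~Deligne, N.~Katz, {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem{DF} V.~Di Gennaro, D.~Franco, {\em Monodromy of a family of hypersurfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009); arXiv:0803.1627.

\bibitem{Ei} D.~Eisenbud, {\em Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem{Fu} W.~Fulton, {\em Intersection Theory}, 2nd ed., Springer, 1998.

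\bibitem{GN} F.~Guill\'en, V.~Navarro Aznar, {\em Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).

\bibitem{Ho} M.~Hochster, {\em The dimension of an intersection in an ambient hypersurface}, Lecture Notes in Math. 862, Springer, 1981.

\bibitem{HW} C.~Huneke, R.~Wiegand, {\em Tensor products of modules, rigidity and local cohomology}, Math. Scand. 81 (1997).

\bibitem{KM} N.~Katz, W.~Messing, {\em Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{Kl} S.~Kleiman, {\em Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969).

\bibitem{KV} A.~Kresch, A.~Vistoli, {\em On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem{Ma} M.~Marshall, {\em Positive Polynomials and Sums of Squares}, Math. Surveys Monogr. 146, Amer. Math. Soc., 2008.

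\bibitem{MPSW} W.~F.~Moore, G.~Piepmeyer, S.~Spiroff, M.~E.~Walker, {\em Hochster's theta invariant and the Hodge--Riemann bilinear relations}, Adv. Math. 226 (2011); arXiv:0910.1289.

\bibitem{PV} A.~Polishchuk, A.~Vaintrob, {\em Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. 161 (2012).

\bibitem{RZ} M.~Rapoport, Th.~Zink, {\em \"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).

\bibitem{Sa} M.~Saito, {\em Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem{St} J.~Steenbrink, {\em Mixed Hodge structure on the vanishing cohomology}, in: Real and Complex Singularities (Oslo 1976), Sijthoff and Noordhoff, 1977.

\bibitem{Wa} M.~E.~Walker, {\em On the vanishing of Hochster's $\theta$ invariant}, Ann. K-Theory 2 (2017); arXiv:1402.0805.

\end{thebibliography}

\end{document}
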